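\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[textwidth=16cm,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{step}{Step}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mres}{\mathbin{\llcorner}}

\title{Atomic decomposition of cycles with coefficients in a normed group:\\
Applications to trace and isoperimetric inequalities}
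\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $k$-dimensional cycle of finite mass in $\R^n$, with coefficients in any complete normed abelian group, is a sum of atoms. The $i$-th atom is a cycle supported in a ball of radius $r_i$, it has mass at most $\theta_i r^k$ in every ball of radius $r$, and $\sum_i\theta_i r_i^k$ is bounded by a dimensional constant times the mass of the original cycle. For real coefficients, decompositions of this type were known when $k=1$ or $k=n-1$. It follows that closed forms of every degree belong to the dimension stable space of Spector and Stolyarov with the optimal exponent. We also obtain $L^1$ trace inequalities for Riesz potentials of cycles in the sharp range, a weighted isoperimetric inequality, and bounded primitives for closed forms in Morrey spaces.
\end{abstract}

\section{Introduction}

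Let $T$ be a $k$-dimensional cycle of finite mass in $\R^n$, with $1\le k\le n-1$. If the coefficients are real, $T$ can be identified with a closed $(n-k)$-form whose components are finite measures. The extreme cases are gradients of BV functions ($k=n-1$) and divergence-free measures ($k=1$). The equation $\partial T=0$ prevents $T$ from charging sets of dimension less than $k$, and it is responsible for several $L^1$ estimates that fail for general measures.

In this paper we give a quantitative form of this principle. We call \emph{atom} of radius $r_0$ and density $\theta$ a $k$-cycle $A$ that is supported in a ball of radius $r_0$ and whose mass measure $\|A\|$ satisfies
\begin{equation}\label{atom}
 \|A\|(B(x,r))\le\theta r^k\qquad\text{for all } x\in\R^n,\ r>0 .
\end{equation}
Thus $\M(A)\le\theta r_0^k$. Our main result, Theorem~\ref{th:main} in Section~\ref{sec:statement}, states that every cycle of finite mass is a sum of atoms $A_i$, of radii $r_i$ and densities $\theta_i$, with
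\begin{equation}\label{decomposition}
 T=\sum_i A_i,\qquad \sum_i\theta_i r_i^k\le C(n)\,\M(T).
\end{equation}
This holds for all $k$ and all complete normed abelian coefficient groups. To the best of our knowledge, \eqref{decomposition} was open for $2\le k\le n-2$, with real as well as with integer coefficients. The proof adapts the projection method that Canevari and Orlandi~\cite{CO} used to construct the topological singular set of a vector-valued map.

The paper is organised as follows. Sections~\ref{sec:background}--\ref{sec:applications} review earlier work, outline the argument and state three applications. Section~\ref{sec:prelim} collects the tools we need on flat chains and intersection indices. The decomposition is constructed in Section~\ref{sec:construction}, and the applications are proved in Section~\ref{sec:proofs}.

\subsection{Background and motivation}\label{sec:background}

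For $k=n-1$, the coarea formula writes a gradient as a superposition of boundaries of sets, and Gustin's boxing inequality~\cite{Gustin} covers each set by balls with $\sum r_i^{n-1}$ controlled by its perimeter. The trace inequality of Meyers and Ziemer~\cite{MZ} rests on these two facts. For $k=1$, Smirnov's theorem~\cite{Smirnov} writes a divergence-free measure as a superposition of curves. Starting from it, Hernandez and Spector~\cite{HS} approximated such measures by combinations of closed curves satisfying~\eqref{atom}, and deduced optimal Lorentz estimates for div-curl systems. Their decomposition led to the trace inequality of Rai\c{t}\u{a}, Spector and Stolyarov~\cite{RSS}, and it was extended to one-dimensional metric currents in~\cite{CGHS}.

Spector and Stolyarov~\cite{SS} placed these results in a scale of atomic spaces $DS_\beta(\R^n)$, which runs from finite measures to the Hardy space. Gradients belong to $DS_{n-1}$ and divergence-free measures belong to $DS_1$. The natural expectation is that $k$-cycles belong to $DS_k$, but the two known proofs do not extend to intermediate $k$. Both begin by splitting the current into surfaces with no loss of mass, and normal currents of intermediate dimension cannot in general be split in this way~\cite{Zworski}. Contracting a $k$-cycle with constant $(k-1)$-forms produces $1$-cycles, but this only gives the exponent $1$ in place of $k$.

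Two geometric decompositions are also close to ours. Gromov~\cite{Gromov} and Wenger~\cite{Wenger} split integral cycles into pieces whose diameter is controlled by their mass. Their argument provides lower density bounds, not the upper bound~\eqref{atom}. Young~\cite{Young} splits cellular cycles with coefficients in $\Z/\nu\Z$ into pieces supported on uniformly rectifiable sets. For those groups his conclusion is stronger than ours. It exploits the fact that the mass of a chain is comparable to the measure of its support, which fails for $\Z$ and $\R$.

\subsection{Sketch of the construction}\label{sec:sketch}

In~\cite{CO}, following Hardt, Kinderlehrer and Lin~\cite{HKL}, one takes a retraction that is singular along a complex $\mathscr X$ and studies the preimage of $\mathscr X$ under $u-y$, for a generic translation $y$. Three features of that construction matter here. Multiplicities are given by intersection indices, so they make sense in any normed group. Estimates are obtained by integrating norms with respect to $y$, so the chains themselves never have to be averaged. Finally, two such chains are compared by interpolating linearly between the maps.

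We apply this scheme to the retraction of $\R^n$ onto the $k$-skeleton of a grid of size $s$, as in the deformation theorem~\cite{FF,White}. We displace the dual grid by a piecewise affine map, choosing one translation for each vertex. The indices of $T$ with the displaced dual cells define a cellular cycle $P_s$. Interpolation between consecutive scales gives cellular $(k+1)$-chains $H_s$ with
\begin{equation}\label{expansion}
 T=\sum_{s\text{ dyadic}}\partial H_s .
\end{equation}
Multiscale expansions of this kind also appear in~\cite{Young}.

The key observation is that a displaced dual cell meets a ball of radius $r$ with probability at most $C(r/s)^k$. Hence the translations can be chosen so that the cells \emph{miss} a given set of small $k$-dimensional Hausdorff content, however much mass that set carries. By a minimisation argument we find sets $E_j$, outside of which $\|T\|$ has density at most $t_j\sim2^j$, and whose contents $\sigma_j$ satisfy $\sum_j t_j\sigma_j\le C\,\M(T)$. At each place and scale, we choose the translations so as to miss the largest set $E_j$ that has small content there. We then group the terms of~\eqref{expansion} into tents over balls that cover the $E_j$, as in the theory of tent spaces~\cite{CMS}. Each group telescopes to an atom.

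\subsection{Applications}\label{sec:applications}

We first consider real coefficients. Following~\cite{SS}, a $k$-atom of $DS_k$ is a scalar measure $a$, supported in a cube $Q$ of side $\ell(Q)$, such that
\[
 a(\R^n)=0,\qquad |a|(\R^n)\le1,\qquad
 \sup_{t>0}t^{(n-k)/2}\|e^{t\Delta}a\|_{L^\infty}\le\ell(Q)^{-k}.
\]

\begin{theorem}\label{th:DS}
Let $T$ be a real $k$-cycle of finite mass in $\R^n$. Each component of $T$ can be written as $\sum_i\lambda_ia_i$, where the $a_i$ are $k$-atoms and $\sum_i|\lambda_i|\le C(n)\,\M(T)$. In particular, the components of $T$ belong to $DS_k(\R^n)$.
\end{theorem}

For a non-negative Borel measure $\nu$, let $\|\nu\|_\beta:=\sup_{x,r}r^{-\beta}\nu(B(x,r))$. We denote by $I_\alpha$ the Riesz potential of order $\alpha$. We fix a Schwartz function $\varphi\ge0$ of integral one, and we set $\varphi_t:=t^{-n}\varphi(\cdot/t)$.

\begin{theorem}\label{th:trace}
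Let $T$ be a real $k$-cycle of finite mass in $\R^n$. For every $\nu$,
\begin{equation}\label{maximal}
 \int\sup_{t>0}\,t^{n-k}|\varphi_t*T|\dd\nu\le C(n,\varphi)\,\|\nu\|_k\,\M(T).
\end{equation}
If $n-k<\alpha<n$, then
\begin{equation}\label{trace}
 \int\sup_{t>0}|\varphi_t*I_\alpha T|\dd\nu\le C(n,\alpha,\varphi)\,\|\nu\|_{n-\alpha}\,\M(T).
\end{equation}
Inequality~\eqref{trace} fails for $0<\alpha\le n-k$.
\end{theorem}

Inequality~\eqref{maximal} plays the role of the boxing inequality in arbitrary codimension. The trace inequality for $k=1$ is the result of~\cite{RSS}, which for general $k$ only covers the range $\alpha>n-1$.

The last application holds for all coefficient groups. For a Borel function $w\ge0$ we consider the Morrey norm
\[
 [w]_p:=\sup_{x,r}\Big(r^{p-n}\int_{B(x,r)}w^p\Big)^{1/p}.
\]

\begin{theorem}\label{th:iso}
Let $n-k<p\le n$.
\begin{enumerate}[label=(\roman*)]
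\item Let $T$ be a compactly supported $k$-cycle of finite mass, with coefficients in a complete normed abelian group, and let $[w]_p<\infty$. There is a compactly supported $(k+1)$-chain $R$ of finite mass such that
\[
 \partial R=T,\qquad\int w\dd\|R\|\le C(n,p)\,[w]_p\,\M(T).
\]
\item If $f$ is a closed $(k+1)$-form on $\R^n$ with $[|f|]_p<\infty$, there is a $k$-form $Y$ such that $\mathrm dY=f$ and $\|Y\|_{L^\infty}\le C(n,p)\,[|f|]_p$.
\end{enumerate}
If $k\le n-2$, statement (ii) fails for $p=n-k$.
\end{theorem}

For $p=n$, the bounded primitive in (ii) is due to Bourgain and Brezis~\cite{BB}. For $k=n-1$, see Phuc and Torres~\cite{PT}. The decomposition into curves of~\cite{HS} gives access to the range $p>n-1$.

\subsection{Concluding remarks}

Our atoms have coefficients in the same group as $T$. For real cycles we do not claim that they are multiples of submanifolds or of integral cycles, and in this respect the one-dimensional result of~\cite{HS} is more precise. On the other hand, \eqref{decomposition} is an exact series, which converges in mass. Our constant depends on the ambient dimension, and we do not know whether it can be made to depend on $k$ only.

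\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{remark}{section}

\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $1\le k\le n-1$ and $c:=n-k$. Unless otherwise stated, $C$ denotes a constant that depends only on $n$. Balls $B(x,r)$ are open.

A number $s$ is dyadic if $s\in2^{\Z}$. We let $\DD_s$ be the set of half-open dyadic cubes of side $s$, and $\DD:=\bigcup_s\DD_s$. A cube $Q\in\DD$ has centre $x_Q$, side $\ell(Q)$ and parent $\widehat Q$. We write $5Q$ for the closed concentric cube of side $5\ell(Q)$, and $Q^+$ for the open concentric cube of side $6\ell(Q)$.

\subsection{Flat chains over a normed group}

Let $(\G,|\cdot|)$ be a complete normed abelian group. We use flat chains with coefficients in $\G$, with flat norm $\F$ and mass $\M$, as in~\cite{Fleming,White}; see also~\cite[Section~2.1]{CO}. A cycle is a chain with zero boundary. For $\G=\R$, cycles of finite mass are the currents of finite mass with zero boundary.

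If $\M(T)<\infty$, the restriction $T\mres A$ is defined for every Borel set $A$. It is countably additive in $A$, and $\|T\|(A):=\M(T\mres A)$ is a finite measure. We will use the following standard facts.
\begin{enumerate}[label=(F\textsubscript{\arabic*})]
\item\label{F1} The mass is lower semi-continuous under flat convergence. For chains of finite mass, so is $T\mapsto\|T\|(U)$ when $U$ is open.
\item\label{F2} If $T$ is a cycle of finite mass, then
\[
 \int_a^b\M\big(\partial(T\mres B(0,t))\big)\dd t\le\|T\|\big(B(0,b)\setminus B(0,a)\big).
\]
\item\label{F3} Let $S$ be a compactly supported chain of finite mass which is either a cycle of positive dimension or a $0$-dimensional boundary. The cone $C_yS$ with vertex $y$ satisfies $\partial C_yS=S$ and, for every Borel $w\ge0$,
\[
 \int w\dd\|C_yS\|\le\int\!\!\int_0^1w(x+\tau(y-x))\,|x-y|\dd\tau\dd\|S\|(x).
\]
\end{enumerate}

\subsection{The intersection index with a random simplex}

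Let $\Gamma$ be an ordered affine $c$-simplex. If $T$ is a polyhedral $k$-chain transverse to $\Gamma$, the index $\I(T,\Gamma)\in\G$ is the signed sum of the multiplicities of $T$ at the intersection points. We set $\I(T,\Gamma):=0$ if $\Gamma$ is degenerate, and we extend $\I$ linearly to formal sums of simplices. By the coarea formula,
\begin{equation}\label{index-mass}
 \int_{\R^n}|\I(T,\Gamma+z)|\dd z\le\M(T)\,\HH^c(\Gamma).
\end{equation}
In general position, a boundary can be moved from one argument of $\I$ to the other, up to a sign. Therefore
\[
 \int_{\R^n}|\I(T,\Gamma+z)|\dd z\le\F(T)\big(\HH^c(\Gamma)+\HH^{c-1}(\partial\Gamma)\big),
\]
as in~\cite[Section~2.1]{CO}.

For a flat chain $T$, we fix polyhedral chains $T_\nu$ with $\sum_\nu\F(T-T_\nu)<\infty$, and we set $\I(T,\Gamma):=\lim_\nu\I(T_\nu,\Gamma)$ whenever the limit exists. This is a Borel function of the vertices of $\Gamma$. It is defined at almost every translate of \emph{every} simplex, and another choice of the $T_\nu$ changes it only on a null set of translates. Inequality~\eqref{index-mass} remains true. The following properties hold at almost every translate of every simplex.
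\begin{enumerate}[label=(I\textsubscript{\arabic*})]
\item\label{I1} $\I(T,\Gamma)$ is additive in $T$, and it vanishes if $\Gamma\cap\spt T=\emptyset$.
\item\label{I2} If $\partial T=0$, then $\I(T,\partial\Delta)=0$ for a $(c+1)$-simplex $\Delta$.
\item\label{I3} Let $\M(T)<\infty$, and let $E$ be the union of a given countable family of cubes. If $\Gamma$ misses the closure of each of these cubes, then $\I(T,\Gamma)=\I(T\mres(\R^n\setminus E),\Gamma)$.
\end{enumerate}
The first two follow by polyhedral approximation. For the third, split $T\mres E$ into countably many pieces with disjoint carriers, each supported in one closed cube, and apply \ref{I1} and~\eqref{index-mass}.

Let $Q\in\DD_s$. Consider at most $n+2$ independent points $p_1,\dots,p_N$, each uniformly distributed in a cube of side at least $s$ contained in $5Q$. A \emph{random simplex attached to $Q$} is a simplex, always contained in $5Q$, each of whose vertices is the sum of some $p_i$ and a constant vector. The next lemma is our version of the change of variables that underlies the estimates of~\cite{HKL,CO}.

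\begin{lemma}\label{lemma:average}
Let $\Gamma$ be a random simplex attached to $Q\in\DD_s$. A Borel property that holds at almost every translate of every simplex holds almost surely for $\Gamma$. If $\Gamma$ has dimension $c$, then
\begin{gather}
 \E\,|\I(T\mres A,\Gamma)|\le Cs^{-k}\,\|T\|(A\cap Q^+),\label{avg1}\\
 \mathbb P(\Gamma\cap\overline R\neq\emptyset)\le Cs^{-k}\min\{\ell(R),s\}^k\label{avg2}
\end{gather}
for every $k$-chain $T$ of finite mass, every Borel set $A$ and every cube $R$.
\end{lemma}

\begin{proof}
The joint density of the $p_i$ is at most $s^{-nN}$. Take $p_1$ and the differences $p_i-p_1$ as new variables. The differences range in a cube of side $10s$ and determine $\Gamma$ up to a translation. Hence, for every Borel function $\Phi\ge0$,
\[
 \E\,\Phi(\Gamma)\le Cs^{-n}\sup_{\Gamma_0}\int_{\{z\colon\Gamma_0+z\subseteq5Q\}}\Phi(\Gamma_0+z)\dd z,
\]
where $\Gamma_0$ ranges over simplices of diameter at most $Cs$. This proves the first assertion.

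On the domain of integration, \ref{I1} allows us to replace $T\mres A$ by $T\mres(A\cap Q^+)$. Since $\HH^c(\Gamma_0)\le Cs^c$, \eqref{avg1} follows from~\eqref{index-mass}. Inequality~\eqref{avg2} is trivial if $\ell(R)\ge s$. Otherwise, the set of $z$ such that $\Gamma_0+z$ meets $\overline R$ has measure at most $Cs^c\ell(R)^k$.
\end{proof}

\subsection{Displaced dual grids}\label{sec:grids}

Let $K_s$ be the cubical complex generated by $\DD_s$. We fix an orientation of each cell $e$ of $K_s$. We denote by $x_e$ its centre, by $s_e:=s$ its scale, and by $Q_e$ a cube of $\DD_s$ whose closure contains $e$.

The dual cell $e^*$ is the cube of complementary dimension whose vertices are the centres of the cubes of $\DD_s$ whose closures contain $e$. It is oriented so that it meets $e$ positively. The incidence number of $e'$ in $\partial e$ equals that of $e^*$ in $\partial(e')^*$, up to a sign that depends only on the dimensions. We give the dual cells their standard triangulation, in which a simplex is a list $(Q_0,\dots,Q_i)$ of vertices that increases in the coordinatewise order. Thus $e^*$ is a signed sum of such ordered simplices, compatibly with boundaries.

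Given maps $u,v\colon\DD_s\to\R^n$, we set
\begin{align*}
 u_*(Q_0,\dots,Q_i)&:=[u(Q_0),\dots,u(Q_i)],\\
 \Pi_{u,v}(Q_0,\dots,Q_i)&:=\sum_{a=0}^i(-1)^a[u(Q_0),\dots,u(Q_a),v(Q_a),\dots,v(Q_i)].
\end{align*}
The second operator is the simplicial form of linear interpolation between $u$ and $v$. It satisfies $\partial\Pi_{u,v}+\Pi_{u,v}\partial=v_*-u_*$. For a $k$-cycle $T$, we define
\[
 P[u]:=\sum_{\dim e=k}\I(T,u_*e^*)\,e,\qquad
 H[u,v]:=\pm\sum_{\dim e=k+1}\I(T,\Pi_{u,v}e^*)\,e .
\]
Suppose that all these indices are defined, and that $\I(T,\partial\Delta)=0$ for every $(c+1)$-simplex $\Delta$ that occurs in $\Pi_{u,v}e^*$ with $\dim e=k$. The coefficient of a $k$-cell $e$ in $\partial H[u,v]$ is then $\pm\I(T,\Pi_{u,v}\partial e^*)=\pm\I(T,v_*e^*-u_*e^*)$. We choose the sign in the definition of $H$ so that
\begin{equation}\label{prism}
 \partial H[u,v]=P[u]-P[v].
\end{equation}

For $z\in[-s/2,s/2]^n$, let $v_{s,z}(Q):=x_Q+z$. Then $P[v_{s,z}]$ is the image of $T$, translated by $-z$, under the retraction onto the $k$-skeleton. White's deformation theorem~\cite[Theorem~1.1 and Proposition~2.2]{White} gives, for every compactly supported cycle $T$ of finite mass,
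\begin{equation}\label{white}
 s^{-n}\int_{[-s/2,s/2]^n}\F(T-P[v_{s,z}])\dd z\le Cs\,\M(T).
\end{equation}

\subsection{A selection lemma}

We will need infinitely many local estimates to hold for a single choice of the translations. This is achieved by the classical method of conditional expectations (see~\cite{ES}).

\begin{lemma}\label{lemma:selection}
Let $(y_i)$ be countably many independent random points, and let $(X_\alpha)$ be non-negative Borel functions of them with finite expectations. Suppose that each $X_\alpha$ depends on at most $D$ points, and that each point enters at most $D$ functions. Then there are values of the $y_i$ for which $X_\alpha\le(2D)^D\,\E X_\alpha$ for all $\alpha$.
\end{lemma}

\begin{proof}
We fix the points one at a time. At each stage, let $m_\alpha$ be the integral of $X_\alpha$ with respect to the points not yet fixed. Fixing the next point affects at most $D$ of the numbers $m_\alpha$. By Markov's inequality, the new value of each of them exceeds $2D$ times the old one with probability at most $1/(2D)$. Hence we can choose the point so that this happens for none of them. Each $m_\alpha$ is affected at most $D$ times, after which it equals $X_\alpha$.
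\end{proof}

\section{The construction of the atoms}\label{sec:construction}

\subsection{Statement of the main result}\label{sec:statement}

\begin{theorem}\label{th:main}
Let $1\le k\le n-1$, let $\G$ be a complete normed abelian group, and let $T$ be a flat $k$-cycle of finite mass in $\R^n$ with coefficients in $\G$. There exist countably many $k$-cycles $A_i$ with coefficients in $\G$, balls $B(x_i,r_i)$ and numbers $\theta_i>0$ with the following properties.
\begin{enumerate}[label=\emph{(P\textsubscript{\arabic*})}, ref=(P\textsubscript{\arabic*})]
\item\label{P1} $\spt A_i\subseteq B(x_i,r_i)$.
\item\label{P2} $\|A_i\|(B(x,r))\le\theta_ir^k$ for all $x\in\R^n$ and $r>0$.
\item\label{P3} $\sum_i\theta_ir_i^k\le C\,\M(T)$, where $C$ depends only on $n$.
\item\label{P4} $T=\sum_iA_i$, and the series converges absolutely in mass.
\end{enumerate}
If $T$ has compact support, the balls can be chosen inside a bounded set.
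\end{theorem}

The statement is invariant under translations and dilations. In Sections~\ref{sec:levels}--\ref{sec:truncation} we assume that $T\neq0$ and $\spt T\subseteq[0,1)^n$, and we set
\[
 \mu:=\|T\|,\qquad m:=\M(T),\qquad t_j:=2^jm\quad\text{for integers } j\ge0 .
\]

\subsection{The levels of density}\label{sec:levels}

For a family $\RR\subseteq\DD$, let $\sigma(\RR):=\sum_{R\in\RR}\ell(R)^k$.

\begin{lemma}\label{lemma:levels}
There are families $\RR_0\supseteq\RR_1\supseteq\cdots$ of dyadic cubes with the following properties. If $E_j:=\bigcup\RR_j$ and $\mu_j:=\mu\mres(\R^n\setminus E_j)$, then $\mu_0=0$ and
\begin{gather}
 \mu_j(B(x,r))\le Ct_jr^k\qquad\text{for all } x,\ r,\ j,\label{frostman}\\
 \sum_{j\ge0}t_j\,\sigma(\RR_j)\le10\,m.\label{content}
\end{gather}
\end{lemma}

\begin{proof}
For $t>0$, let
\[
 J_t(\RR):=\mu\Big(\R^n\setminus\bigcup\RR\Big)+t\,\sigma(\RR),\qquad f(t):=\inf_{\RR\subseteq\DD}J_t(\RR).
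\]
The function $f$ is non-decreasing, and $0\le f\le m$. For $j\ge1$, take a family $\RR'$ with $J_{t_j}(\RR')\le f(t_j)+2^{-j}m$, and let $\mu'$ be the restriction of $\mu$ to the complement of $\bigcup\RR'$.

Consider the dyadic cubes $Q$ such that $\mu'(Q)>t_j\ell(Q)^k$. Their sides are bounded, so each is contained in a maximal one. The maximal ones are disjoint, and adding them to $\RR'$ does not increase $J_{t_j}$. The enlarged family $\RR'_j$ satisfies
\[
 \mu\Big(Q\setminus\bigcup\RR'_j\Big)\le t_j\,\ell(Q)^k\qquad\text{for every } Q\in\DD .
\]
Using $\RR'_j$ as a competitor for $f(t_{j-1})$, we obtain
\[
 f(t_{j-1})\le J_{t_j}(\RR'_j)-\tfrac12t_j\,\sigma(\RR'_j)
 \le f(t_j)+2^{-j}m-\tfrac12t_j\,\sigma(\RR'_j).
\]
Summation over $j$ gives $\sum_{j\ge1}t_j\sigma(\RR'_j)\le4m$. We set $\RR'_0:=\{[0,1)^n\}$ and $\RR_j:=\bigcup_{i\ge j}\RR'_i$. Then~\eqref{content} follows from $\sum_{j\le i}t_j\le2t_i$. We obtain~\eqref{frostman} by covering a ball with boundedly many dyadic cubes of comparable size.
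\end{proof}

Let $\varepsilon=\varepsilon(n)\in(0,1)$ be a constant, which will be fixed in Proposition~\ref{prop:expansion}. The \emph{level} $j(Q)$ of a dyadic cube $Q$ is the least $j\ge0$ such that
\begin{equation}\label{light}
 \sum_{R\in\RR_j\colon\overline R\cap Q^+\neq\emptyset}\min\{\ell(R),\ell(Q)\}^k\le\varepsilon\,\ell(Q)^k .
\end{equation}
By~\eqref{content} we have $\sigma(\RR_j)\le10\cdot2^{-j}$. Hence $j(Q)$ is finite, and $j(Q)=0$ if $\varepsilon\ell(Q)^k\ge10$. Since the families are nested, \eqref{light} holds exactly when $j\ge j(Q)$.

\begin{lemma}\label{lemma:cover}
For each $j\ge0$ there is a countable family $\BB_j$ of closed balls, whose radii satisfy $\sum_{B\in\BB_j}r_B^k\le C\varepsilon^{-1}\sigma(\RR_j)$, such that every $Q\in\DD$ with $j(Q)>j$ is contained in a ball of $\BB_j$.
\end{lemma}

\begin{proof}
For $Q\in\DD$, let $B_Q$ be the closed ball with centre $x_Q$ and radius $4\sqrt n\,\ell(Q)$. We put in $\BB_j$ all the balls $B_R$ with $R\in\RR_j$.

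Let $j(Q)>j$. If a cube $R$ in the sum~\eqref{light} has $\ell(R)\ge\ell(Q)$, then $Q\subseteq B_R$. Otherwise all the cubes in that sum lie in $B_Q$, and
\[
 \varepsilon\,\ell(Q)^k<\sum_{R\in\RR_j\colon R\subseteq B_Q}\ell(R)^k .
\]
The balls $B_Q$ of this second kind have bounded radii. By Vitali's covering lemma, each of them is contained in the five-fold enlargement of a ball from a disjoint subfamily. For this subfamily, $\sum\ell(Q)^k\le\varepsilon^{-1}\sigma(\RR_j)$. We add the enlarged balls to $\BB_j$.
\end{proof}

\subsection{The choice of the translations}

\begin{prop}\label{prop:expansion}
If $\varepsilon=\varepsilon(n)$ is small enough, then for every dyadic $s$ there exist a cellular $k$-chain $P_s$ and a cellular $(k+1)$-chain $H_s$ of $K_s$, each with finitely many cells, such that:
\begin{enumerate}[label=(\roman*)]
\item $\partial H_s=P_s-P_{2s}$;
\item if $Q\in\DD_s$ and $e\subseteq\overline Q$, the coefficient of $e$ in $P_s$ or in $H_s$ has norm at most $Cs^{-k}\mu_j(Q^+)$, for every $j\ge j(Q)$;
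\item $\F(T-P_s)\le Csm$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(y_Q)_{Q\in\DD}$ be independent points, with $y_Q$ uniformly distributed in $Q$. We define two maps on $\DD_s$ by
\[
 u_s(Q):=y_Q,\qquad\widehat u_s(Q):=y_{\widehat Q},
\]
and we set $P_s:=P[u_s]$ and $H_s:=H[u_s,\widehat u_s]$.

\setcounter{step}{0}
\begin{step}[Comparison of consecutive scales]
We claim that $P[\widehat u_s]=P_{2s}$. Let $e$ be a $k$-cell of $K_s$. If $e$ lies in a $k$-cell $\widehat e$ of $K_{2s}$, then passing to parents maps the ordered triangulation of $e^*$ onto that of $\widehat e^{\,*}$. With compatible orientations, the coefficients of $e$ and $\widehat e$ agree.

Otherwise, in one of the directions spanned by $e^*$, any two neighbouring vertices of $e^*$ have the same parent. Every $c$-simplex of $e^*$ has an edge in that direction. Hence every simplex of $(\widehat u_s)_*e^*$ is degenerate, and the coefficient of $e$ is zero. This proves the claim.
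\end{step}

\begin{step}[Local random variables]
Fix $Q\in\DD_s$. Let $\mathscr S_Q$ be the set of $c$-simplices that occur in $(u_s)_*e^*$ or in $\Pi_{u_s,\widehat u_s}e^*$, for cells $e\subseteq\overline Q$. Their number is at most $C$, and they are random simplices attached to $Q$. If $z$ is uniformly distributed in $[-s/2,s/2]^n$ and independent of the $y$'s, the simplices of $\Pi_{u_s,v_{s,z}}e^*$ are attached to $Q$ as well, and so are the $(c+1)$-simplices involved in~\eqref{prism}.

We define four functions of the $y$'s. The first, $X^1_Q$, is the indicator of the event that some $\Gamma\in\mathscr S_Q$ meets $\overline R$ for some $R\in\RR_{j(Q)}$. Next,
\begin{align*}
 X_Q^2&:=\sum_{\Gamma\in\mathscr S_Q}\big|\I\big(T\mres(\R^n\setminus E_{j(Q)}),\Gamma\big)\big|,\\
 X_Q^3&:=s^{-n}\int_{[-s/2,s/2]^n}\ \sum_{e\subseteq\overline Q,\ \dim e=k+1}\big|\I(T,\Pi_{u_s,v_{s,z}}e^*)\big|\dd z .
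\end{align*}
Finally, $X^4_Q$ is the indicator of the event that at least one of the following statements fails:
\begin{itemize}
\item the indices attached to the cells $e\subseteq\overline Q$ are defined (for almost every $z$, if they involve $z$);
\item \ref{I3} holds for every $\Gamma\in\mathscr S_Q$, with the family $\RR_{j(Q)}$;
\item for $k$-cells $e\subseteq\overline Q$, \ref{I2} holds for the simplices of $\Pi_{u_s,\widehat u_s}e^*$, and for those of $\Pi_{u_s,v_{s,z}}e^*$ for almost every $z$.
\end{itemize}
Undefined indices are given the value zero in $X^2_Q$ and $X^3_Q$. By Lemma~\ref{lemma:average} and~\eqref{light},
\[
 \E X^1_Q\le C\varepsilon,\qquad \E X^2_Q\le Cs^{-k}\mu_{j(Q)}(Q^+),\qquad
 \E X^3_Q\le Cs^{-k}\mu(Q^+),\qquad \E X^4_Q=0,
\]
with $C$ independent of $\varepsilon$.
\end{step}

\begin{step}[Selection]
The functions attached to $Q$ depend only on the points associated with $Q$, with its neighbours in $\DD_s$, and with their parents. Hence Lemma~\ref{lemma:selection} applies with $D=D(n)$. We fix $\varepsilon$ so that $(2D)^DC\varepsilon<1$, and we take the points given by the lemma. Since $X^1_Q$ and $X^4_Q$ are indicators, they vanish for every $Q$.

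Property (i) now follows from~\eqref{prism} and Step~1. For $\Gamma\in\mathscr S_Q$, \ref{I3} gives
\[
 |\I(T,\Gamma)|\le X^2_Q\le Cs^{-k}\mu_{j(Q)}(Q^+).
\]
This proves (ii), because $\mu_j$ increases with $j$. It also shows that $P_s$ and $H_s$ have finitely many cells.

For almost every $z$ we have $P_s-P[v_{s,z}]=\partial H[u_s,v_{s,z}]$. The average with respect to $z$ of $\M(H[u_s,v_{s,z}])$ is at most $s^{k+1}\sum_{Q\in\DD_s}X^3_Q\le Csm$. Together with~\eqref{white}, this proves (iii).\qedhere
\end{step}
\end{proof}

Let $h_e$ be the coefficient of the $(k+1)$-cell $e$ in $H_{s_e}$. Since $\mu_0=0$, property (ii) shows that
\begin{equation}\label{nonzero}
 h_e\neq0\quad\Longrightarrow\quad j(Q_e)\ge1\ \text{ and }\ Q_e^+\cap[0,1]^n\neq\emptyset .
\end{equation}
It also shows that $P_s=0$ and $H_s=0$ when $\varepsilon s^k\ge10$, and that $\M(H_s)\le Csm$. Therefore the series $\sum_eh_ee$, taken over the cells of all scales, converges absolutely in mass. By (i) and (iii),
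\begin{equation}\label{series}
 P_t=\sum_{s\ge t}\partial H_s,\qquad T=\partial\sum_eh_e\,e .
\end{equation}

\subsection{Truncation at a variable scale}\label{sec:truncation}

Let $L:=30\sqrt n$. For an $L^{-1}$-Lipschitz function $\rho\colon\R^n\to[0,\infty)$, we define the cycle
\[
 T^\rho:=\partial\sum_{e\colon s_e>\rho(x_e)}h_e\,e .
\]

\begin{lemma}\label{lemma:truncation}
Let $j\ge0$, and suppose that
\begin{equation}\label{hp}
 j(Q)\le j\qquad\text{for every } Q\in\DD \text{ such that } \ell(Q)>\min_{\overline Q}\rho .
\end{equation}
Then $T^\rho$ has finite mass, and $\|T^\rho\|(B(x,r))\le Ct_jr^k$ for all $x$ and $r$.
\end{lemma}

\begin{proof}
Condition~\eqref{hp} is preserved if $\rho$ is replaced by $\max\{\rho,\delta\}$. The corresponding cycles are supported in a fixed compact set, and they converge to $T^\rho$ in the flat norm as $\delta\to0$. By \ref{F1}, we may therefore assume that $\rho\ge\delta>0$. Then $T^\rho$ is a finite sum.

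\setcounter{step}{0}
\begin{step}[Small balls]
Fix $x$, and set $d:=\rho(x)$ and $U:=B(x,d)$. If a cell $e$ of $K_s$ meets $U$, every $x'\in e$ satisfies $|x'-x|\le d+\sqrt n\,s$, and hence $|\rho(x')-d|\le(d+s)/8$. It follows that
\[
 \rho<s\ \text{ on } e\quad\text{if } s\ge2d,\qquad\qquad\rho>s\ \text{ on } e\quad\text{if } s\le d/2 .
\]
Let $t$ be the dyadic number with $2d\le t<4d$. Among the cells that meet $U$, the sum defining $T^\rho$ contains all those of scale at least $t$, and none of scale at most $d/2$. By~\eqref{series},
\begin{equation}\label{local}
 T^\rho=P_t+\sum_eh_e\,\partial e\qquad\text{in } U,
\end{equation}
where the sum is over the cells $e$ that meet $U$ and satisfy $d/2<s_e<t$ and $s_e>\rho(x_e)$.

At most $C$ cells contribute to the right-hand side of~\eqref{local} in $U$. For each of them, including the cells of $P_t$, we have $\ell(Q_e)>\rho(x_e)$, so $j(Q_e)\le j$ by~\eqref{hp}. Moreover $Q_e^+\subseteq B(x,15\sqrt n\,d)=B(x,Ld/2)$. Proposition~\ref{prop:expansion}.(ii) gives
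\begin{equation}\label{small}
 \|T^\rho\|(B(x,r))\le C\Big(\frac r{\rho(x)}\Big)^k\mu_j\big(B(x,L\rho(x)/2)\big)\qquad\text{for } r\le\rho(x).
\end{equation}
By~\eqref{frostman}, the right-hand side is at most $Ct_jr^k$.
\end{step}

\begin{step}[Large balls]
Let $r>\rho(x)$, so that $\rho\le2r$ on $B(x,r)$. Choose a maximal set of points $x_i\in B(x,r)$ such that the balls $B(x_i,\rho(x_i)/4)$ are disjoint. Since $\rho$ is $L^{-1}$-Lipschitz, the balls $B(x_i,\rho(x_i))$ cover $B(x,r)$.

On the ball $B_i:=B(x_i,L\rho(x_i)/2)$ we have $\rho(x_i)/2\le\rho\le3\rho(x_i)/2$. Thus the balls $B_i$ that contain a given point have comparable radii, and a volume comparison shows that there are at most $C$ of them. All the $B_i$ lie in $B(x,(1+L)r)$. By~\eqref{small} and~\eqref{frostman},
\[
 \|T^\rho\|(B(x,r))\le C\sum_i\mu_j(B_i)\le C\mu_j\big(B(x,(1+L)r)\big)\le Ct_jr^k.\qedhere
\]
\end{step}
\end{proof}

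\subsection{Proof of Theorem~\ref{th:main}}

\begin{proof}
\setcounter{step}{0}
\begin{step}[Reduction to compact support]
Let $S_t:=\partial(T\mres B(0,t))$. By \ref{F2}, there are radii $t\to\infty$ along which $t\,\M(S_t)\to0$. By \ref{F3}, the compactly supported cycles $T\mres B(0,t)-C_0S_t$ converge to $T$ in mass along these radii. Passing to a subsequence and taking differences, we write $T$ as a series of compactly supported cycles whose masses sum to at most $2\M(T)$. It suffices to decompose each of them. After a translation and a dilation, we may therefore assume that we are in the setting of Sections~\ref{sec:levels}--\ref{sec:truncation}.
\end{step}

\begin{step}[Grouping the cells]
Let $\mathscr A$ be the set of pairs $\alpha=(j,B)$ with $j\ge0$ and $B\in\BB_j$. For such a pair, we write $j_\alpha:=j$, and we denote by $x_\alpha$ and $r_\alpha$ the centre and the radius of $B$. By Lemma~\ref{lemma:cover} and~\eqref{content},
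\begin{equation}\label{cost}
 \sum_{\alpha\in\mathscr A}t_{j_\alpha}r_\alpha^k\le Cm .
\end{equation}
In particular $r_\alpha\le C$, and only finitely many radii exceed any given positive number.

We order $\mathscr A$ totally, so that $\beta\prec\alpha$ whenever $j_\beta>j_\alpha$; pairs with the same $j$ follow a fixed enumeration. We define
\[
 \rho_\alpha(x):=\max\big\{4r_\alpha-L^{-1}|x-x_\alpha|,\,0\big\},\qquad
 \rho^-_\alpha:=\sup_{\beta\prec\alpha}\rho_\beta,\qquad
 \rho^+_\alpha:=\max\{\rho^-_\alpha,\rho_\alpha\},
\]
with the convention that an empty supremum is zero. These functions are $L^{-1}$-Lipschitz, and the supremum is attained wherever it is positive. If a cube $Q$ is contained in the ball of $\alpha$, then $r_\alpha\ge\ell(Q)/2$, and so
\begin{equation}\label{tent}
 \rho_\alpha\ge3r_\alpha\ge\ell(Q)\qquad\text{on }\overline Q .
\end{equation}

Let $e$ be a cell with $h_e\neq0$. By~\eqref{nonzero} and Lemma~\ref{lemma:cover}, $Q_e$ is contained in a ball of $\BB_0$. By~\eqref{tent}, the finite set $\{\alpha\colon\rho_\alpha(x_e)\ge s_e\}$ is not empty. We assign $e$ to its first element. Equivalently, $e$ is assigned to $\alpha$ if and only if $\rho^-_\alpha(x_e)<s_e\le\rho^+_\alpha(x_e)$. We set
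\[
 A_\alpha:=\partial\sum_{e\text{ assigned to }\alpha}h_e\,e=T^{\rho^-_\alpha}-T^{\rho^+_\alpha}.
\]
By~\eqref{series}, $T=\sum_\alpha A_\alpha$, with absolute convergence in the flat norm.
\end{step}

\begin{step}[Each $A_\alpha$ is an atom]
If $e$ is assigned to $\alpha$, then $s_e\le4r_\alpha$ and $|x_e-x_\alpha|<4Lr_\alpha$. Hence $\spt A_\alpha\subseteq B(x_\alpha,5Lr_\alpha)$.

Let $j:=j_\alpha$. Every pair $(j+1,B)$ precedes $\alpha$. If $j(Q)>j+1$, then $Q$ is contained in a ball of $\BB_{j+1}$, and~\eqref{tent} gives $\rho^\pm_\alpha\ge\ell(Q)$ on $\overline Q$. Thus both functions $\rho^\pm_\alpha$ satisfy~\eqref{hp} with $j+1$ in place of $j$. Lemma~\ref{lemma:truncation} yields
\[
 \|A_\alpha\|(B(x,r))\le Ct_{j_\alpha}r^k\qquad\text{for all } x,\ r .
\]
This proves \ref{P1} and \ref{P2}, with radius $5Lr_\alpha$ and density $Ct_{j_\alpha}$. Property \ref{P3} is~\eqref{cost}. It implies that $\sum_\alpha\M(A_\alpha)<\infty$, so \ref{P4} holds too.

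Finally, we discard the indices $\alpha$ to which no cell is assigned. By~\eqref{nonzero}, the remaining balls lie in a bounded set.\qedhere
\end{step}
\end{proof}

\section{Applications to trace and isoperimetric inequalities}\label{sec:proofs}

In this section, constants may also depend on $\varphi$, $\alpha$ and $p$.

\subsection{Dimension stable spaces and trace inequalities}

\begin{proof}[Proof of Theorems~\ref{th:DS} and~\ref{th:trace}]
Let $A$ be a real atom of density $\theta$, supported in $B(x_0,r)$. Constant $k$-forms are exact and $A$ is a compactly supported cycle, so each component of $A$ has integral zero.

By~\eqref{atom} and the decay of $\varphi$, we have $t^{n-k}|\varphi_t*A|\le C\theta$ everywhere, for all $t>0$. Take $\varphi$ to be the Gaussian. Then each component of $A$, divided by $C\theta r^k$, is a $k$-atom of $DS_k$ associated with a cube of side $2r$. Theorem~\ref{th:DS} follows from Theorem~\ref{th:main}.

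We return to a general $\varphi$. We have $t^{n-k}|\nabla\varphi_t(z)|\le C|z|^{-k-1}$, uniformly in $t$. For $|x-x_0|\ge2r$, the vanishing of the integral of $A$ gives $t^{n-k}|\varphi_t*A|(x)\le C\theta r^{k+1}|x-x_0|^{-k-1}$. Therefore
\[
 \sup_{t>0}t^{n-k}|\varphi_t*A|(x)\le C\theta\Big(1+\frac{|x-x_0|}r\Big)^{-k-1}.
\]
Summing over dyadic annuli, we see that the integral of the right-hand side with respect to $\nu$ is at most $C\theta r^k\|\nu\|_k$. Inequality~\eqref{maximal} follows by summation over the atoms of $T$.

Now let $\beta:=n-\alpha\in(0,k)$, and let $N_t:=\varphi_t*|\cdot|^{-\beta}$. Each $N_t$ is bounded and continuous. Since $\beta+1<n$, we have $|N_t(z)|\le C|z|^{-\beta}$ and $|\nabla N_t(z)|\le C|z|^{-\beta-1}$, uniformly in $t$. Because $\beta<k$, \eqref{atom} implies
\[
 \int|x-z|^{-\beta}\dd\|A\|(z)\le C\theta r^{k-\beta}\qquad\text{for every } x .
\]
Using again the vanishing integral when $|x-x_0|\ge2r$, we obtain
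\[
 \sup_{t>0}|N_t*A|(x)\le C\theta r^{k-\beta}\Big(1+\frac{|x-x_0|}r\Big)^{-\beta-1}.
\]
The integral of the right-hand side with respect to $\nu$ is at most $C\theta r^k\|\nu\|_\beta$, and~\eqref{trace} follows by summation.

It remains to show that the range of $\alpha$ is sharp. Let $T_0$ be the boundary of the $(k+1)$-dimensional box $[-1,1]^k\times[0,1]\times\{0\}$. Near the origin, $T_0$ coincides with the plane $V:=\R^k\times\{0\}$. If $\alpha=n-k$, the integrand in~\eqref{trace} is infinite on $V$ near the origin, and we take $\nu:=\HH^k\mres V$. If $\alpha<n-k$, then $|I_\alpha T_0|\ge C^{-1}\dist(\cdot,V)^{\alpha-n+k}$ near the origin. The measure $\nu:=\dist(x,V)^{-\alpha}\dd x$ satisfies $\|\nu\|_{n-\alpha}<\infty$, and the integral in~\eqref{trace} diverges because $\dist(\cdot,V)^{k-n}$ is not locally integrable.
\end{proof}

\subsection{Weighted fillings and bounded primitives}

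\begin{proof}[Proof of Theorem~\ref{th:iso}]
\setcounter{step}{0}
\begin{step}[Filling an atom]
Let $A$ be an atom of density $\theta$, supported in a ball $B$ of radius $r$. We average the inequality in \ref{F3} over $y\in B$. For fixed $x\in B$, we substitute $z=x+\tau(y-x)$, and we note that $z\in B$ and $\tau\ge|z-x|/(2r)$. This gives
\begin{align*}
 \frac1{|B|}\int_B\int w\dd\|C_yA\|\dd y
 &\le C\int\!\!\int_B\frac{w(z)}{|z-x|^{n-1}}\dd z\dd\|A\|(x)\\
 &\le C\sum_{t\le4r}t^{1-n}\int_Bw(z)\,g_t(z)\dd z,
\end{align*}
where $t$ is dyadic and $g_t(z):=\|A\|(B(z,t))$. We have $\|g_t\|_{L^\infty}\le\theta t^k$ and $\|g_t\|_{L^1}\le C\theta r^kt^n$, while $\|w\|_{L^p(B)}\le[w]_p\,r^{n/p-1}$. By H\"older's inequality, the term of scale $t$ is at most
\[
 C[w]_p\,\theta r^k\,(t/r)^{1-(n-k)/p}.
\]
Since $p>n-k$, these terms are summable. Hence there is $y\in B$ such that $\int w\dd\|C_yA\|\le C[w]_p\,\theta r^k$.
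\end{step}

\begin{step}[Proof of (i)]
We decompose $T$ by Theorem~\ref{th:main}, with all the balls in a bounded set. Let $R$ be the sum of the cones provided by Step~1. The radii $r_i$ are bounded and the $i$-th cone has mass at most $2\theta_ir_i^{k+1}$, so the series converges in mass. Then $\partial R=T$, and the estimate follows from \ref{P3}.
\end{step}

\begin{step}[Proof of (ii)]
Let $S$ be a smooth, compactly supported $(k+1)$-vector field, regarded as a current. We claim that
\begin{equation}\label{dual}
 |\langle S,f\rangle|\le C\,[|f|]_p\,\M(\partial S).
\end{equation}
Mollification preserves closedness and does not increase the Morrey norm, so we may assume that $f$ is smooth. Let $R$ be the filling of $\partial S$ given by (i), with $w=|f|$. The current $S-R$ is a compactly supported cycle and $f$ is exact, so $\langle S,f\rangle=\langle R,f\rangle$. This proves~\eqref{dual}.

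By the Hahn--Banach theorem, the functional $\partial S\mapsto\langle S,f\rangle$ extends to the space of $k$-vector fields in $L^1$, with the same bound. It is represented by a bounded $k$-form $Y$, and $\mathrm dY=f$ in the sense of distributions.
\end{step}

\begin{step}[Sharpness]
Let $p=n-k\ge2$, and write $x=(x',x'')\in\R^k\times\R^{n-k}$. Let $\chi\ge0$ be a smooth function, supported in $B(0,1/4)$ and equal to one near the origin. We set
\[
 \omega:=\chi(x)\,\log\log(1/|x''|)\dd x_1\wedge\dots\wedge\mathrm dx_k,\qquad f:=\mathrm d\omega .
\]
The function $\log\log(1/|x''|)$ belongs to $W^{1,n-k}$ near the origin of $\R^{n-k}$. Hence $\int_{B(x,r)}|f|^p\le Cr^k=Cr^{n-p}$ for all $x$ and $r$, that is, $[|f|]_p<\infty$.

Suppose that $f=\mathrm dY$ with $Y$ bounded, and let $T_0$ be the boundary of the box considered above. The mollifications $\omega_\delta$ and $Y_\delta$ differ by an exact form, so $|\langle T_0,\omega_\delta\rangle|=|\langle T_0,Y_\delta\rangle|$ is bounded independently of $\delta$. However, the only face of the box that meets the support of $\chi$ lies in $\{x''=0\}$, and so $|\langle T_0,\omega_\delta\rangle|\to\infty$ as $\delta\to0$. This is a contradiction.\qedhere
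\end{step}
\end{proof}

\end{document}
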